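\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thml}{Theorem}
\renewcommand*{\thethml}{\Alph{thml}}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CCC}{{\sf C}}
\newcommand{\SSS}{{\sf S}}
\newcommand{\AAA}{{\sf A}}
\newcommand{\QQQ}{{\sf Q}}
\newcommand{\normal}{\trianglelefteq}
\newcommand{\cent}[2]{\mathbf{C}_{#1}(#2)}
\newcommand{\zent}[1]{\mathbf{Z}(#1)}
\newcommand{\oh}[2]{\mathbf{O}_{#1}(#2)}

\begin{document}

\title[Characters in a block and in its defect group]{The number of characters in a block and in its defect group}
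\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a Brauer $p$-block of a finite group with defect group $D$. We prove that $k(B)\leq k(D)^c$ for an absolute constant $c$, where $k(D)$ is the number of irreducible characters of $D$. We also disprove the two inequalities $k(B)\leq k_0(B)k(D')$ and $k(B)\leq l(B)k(D)$ conjectured by Malle and Navarro in 2006. Both fail for principal blocks of solvable groups, the first one at every prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a $p$-block of a finite group $G$ and let $D$ be a defect group of $B$. We write $k(B)$, $k_0(B)$ and $l(B)$ for the numbers of irreducible characters, height zero characters and irreducible Brauer characters in $B$, and $k(X)$ for the number of conjugacy classes of a finite group $X$. The classical general estimate for $k(B)$ is the theorem of R. Brauer and W. Feit \cite{BF},
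$$k(B)\leq \frac14|D|^2+1,$$
and Brauer's $k(B)$-conjecture asks for the bound $|D|$. In the opposite direction, Brauer's Problem 21 asks for a bound on $|D|$ in terms of $k(B)$. The case $k(B)=5$ was settled by J. M. Mart\'inez, N. Rizo and L. Sanus \cite{MRS}, assuming the Alperin--McKay conjecture, and X. Fan \cite{Fan} has recently given a solution of the general problem.

These statements compare $k(B)$ with the order of $D$. For a nonabelian $D$ the order can be a poor measure. A nilpotent block has exactly $k(D)$ characters, and L. G. Kov\'acs and C. R. Leedham-Green \cite{KL} found groups of order $p^p$ with fewer than $p^3$ classes. It is therefore natural to compare $k(B)$ with $k(D)$. In 2006, G. Malle and G. Navarro \cite{MN} conjectured that every block satisfies
\begin{equation}\label{eq:MN}
k(B)\leq k_0(B)\,k(D')\qquad\text{and}\qquad k(B)\leq l(B)\,k(D).
\end{equation}
These inequalities have been checked for many families of blocks (see \cite{MN}, \cite{Sam} and, for quasisimple groups, \cite{Mal}). As far as we know, they have remained open even for solvable groups, and the only general bound for $k(B)$ in terms of $k(D)$ has been the exponential one that comes from $|D|\leq 2^{k(D)}$.

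Our first result is that the Brauer--Feit theorem holds with $k(D)$ in place of $|D|$, at the price of a larger exponent.

\begin{thml}\label{thm:A}
There is an absolute constant $c$ such that
$$k(B)\leq k(D)^c$$
for every prime $p$ and every $p$-block $B$ of a finite group with defect group $D$.
\end{thml}

For the groups of Kov\'acs and Leedham-Green, Theorem \ref{thm:A} gives $k(B)\leq p^{3c}$, where the $k(B)$-conjecture predicts only $p^p$. The second result shows that the more precise bounds \eqref{eq:MN} are false, and that they cannot be repaired by a constant factor.

\begin{thml}\label{thm:B}
Both conjectures of Malle and Navarro are false. More precisely:
\begin{enumerate}
\item For every prime $p$ there are $\varepsilon>0$ and infinitely many solvable groups whose principal $p$-block satisfies
$$k(B)>\big(k_0(B)\,k(D')\big)^{1+\varepsilon}.$$
\item There are $\varepsilon>0$ and infinitely many solvable groups whose principal $2$-block satisfies
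$$k(B)>\big(l(B)\,k(D)\big)^{1+\varepsilon}.$$
\end{enumerate}
\end{thml}

For instance, the first inequality in \eqref{eq:MN} fails for the unique $2$-block of $\SL_2(3)\wr\CCC_{32}$. The proof of Theorem \ref{thm:B} is elementary.

The proof of Theorem \ref{thm:A} uses the classification of finite simple groups. After the reductions of Fong--Reynolds and K\"ulshammer--Puig, we show that
$$|D:\oh pG|\leq k(D)^c.$$
Thus a defect group with few classes is close to being normal. We deduce this from a statement on Sylow subgroups. Since a defect group is a Sylow subgroup of the centralizer of a $p$-regular element, no parametrization of the blocks of quasisimple groups is needed. The method of counting classes through orbits on subsets is taken from L. Pyber \cite{Pyb}, and the use of a block of $V\rtimes X$ to bound $k(X)$ is familiar from the $k(GV)$-problem (see \cite{KR}).

We have not computed $c$, and Theorem \ref{thm:A} improves on the Brauer--Feit bound only when $k(D)<|D|^{2/c}$. The $2$-block of $\SL_2(3)$ shows that $c\geq\log_57$. For $p$-solvable groups and odd $p$ we obtain an explicit exponent, which tends to $2$ as $p$ grows (Proposition \ref{pro:explicit}). We do not know whether the second inequality in \eqref{eq:MN} can fail at an odd prime.

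In Section \ref{sec:red} we reduce Theorem \ref{thm:A} to the statement on Sylow subgroups. Section \ref{sec:sylow} treats simple groups and $p$-solvable groups, and Section \ref{sec:proof} completes the proof. The counterexamples are constructed in Section \ref{sec:ex}.

\section{The reduction}\label{sec:red}

Our notation for blocks is that of \cite{Nav}. The letter $c$ denotes an absolute constant, independent of $p$ and of the groups involved, whose value may change from one statement to the next.

\subsection{Preliminary results}

\begin{lem}\label{lem:classes}
Let $X$ be a finite group, $H\leq X$ and $N\normal X$.
\begin{enumerate}
\item We have $k(X/N)\leq k(X)\leq |N|\,k(X/N)$. Also $k(H)\leq |X:H|\,k(X)$ and $k(X)\leq |X:H|\,k(H)$.
\item If $\theta\in\Irr(N)$, then $|\Irr(X|\theta)|\leq k(X_\theta/N)$.
\item If $X$ is solvable of derived length at most $d$, then $|X|\leq k(X)^{2^d-1}$.
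\end{enumerate}
\end{lem}
\begin{proof}
Parts (i) and (ii) are in \cite{Gal}. By (i), the terms of the derived series satisfy
$$|X:X^{(i+1)}|\leq |X:X^{(i)}|\,k(X^{(i)})\leq |X:X^{(i)}|^2\,k(X),$$
and (iii) follows by induction (see also \cite{Ber}).
\end{proof}

We say that a subgroup $U$ of a finite $p$-group $P$ is \emph{large} if $|P:U|\leq k(P)^c$. Each assertion that a subgroup is large means that one absolute constant works for all the groups covered by the assertion. Lemma \ref{lem:classes} gives three rules.
\begin{itemize}
\item The preimage in $P$ of a large subgroup of a quotient of $P$ is large.
\item If $U\normal P$ and $P/U$ has bounded derived length, then $U$ is large.
\item A large subgroup of a large subgroup is large. Indeed, if $|P:U|\leq k(P)^a$ and $|U:W|\leq k(U)^b$, then $|P:W|\leq k(P)^{a+b(a+1)}$.
\end{itemize}
The last rule is applied only a bounded number of times in the whole paper.

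\begin{lem}\label{lem:subsets}
Suppose that a $p$-group $P$ acts on a set of size $n$ with at most $r$ orbits on its subsets. Then the kernel of the action has index at most $2^n$, and $2^n\leq r^c$.
\end{lem}
\begin{proof}
We have $(n!)_p\leq p^{n/(p-1)}\leq 2^n$. The second inequality is a special case of \cite[Theorem 1]{BP}.
\end{proof}

\begin{lem}\label{lem:components}
Let $S=S_1\times\dots\times S_n$ be a normal subgroup of $X$, with every $S_i$ nonabelian simple. Let $P$ be a $p$-subgroup of $X$ such that $P\cap S_i\neq1$ for all $i$. Then $P\cap S\cent XS$ is large in $P$.
\end{lem}
\begin{proof}
Every subset of $\{S_1,\dots,S_n\}$ is the support of an element of $P\cap S$, so $P$ has at most $k(P)$ orbits on these subsets. By Lemma \ref{lem:subsets}, the subgroup $P_0$ of $P$ that normalizes every $S_i$ is large. The quotient $P_0/(P\cap S\cent XS)$ embeds in $\prod_i\Out(S_i)$, which by the classification is solvable of derived length at most $3$.
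\end{proof}

Next we collect what we need from block theory.

\begin{lem}\label{lem:blocks}
Let $B$ be a $p$-block of $G$ with defect group $D$.
\begin{enumerate}
\item $k(B)\leq|D|^2$.
\item $D$ is a Sylow $p$-subgroup of $\cent Gx$ for some $p$-regular $x\in G$.
\item If $B$ covers a $G$-invariant block $b$ of $N\normal G$, then $D\cap N$ is a defect group of $b$. If moreover $R\,\cent GR\leq N$ for some normal $p$-subgroup $R$ of $G$, then $B$ is the only block covering $b$, and $DN/N$ is a Sylow $p$-subgroup of $G/N$.
\item If $G=N_1\cdots N_r$ is a central product, then $B$ covers a unique block $b_i$ of each $N_i$, and $D$ is a product of defect groups of the $b_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from \cite{BF}. For (ii) see \cite[Chapter 4]{Nav}, and for (iii) see \cite[Chapter 9]{Nav}. For (iv), write $G$ as a quotient of $N_1\times\dots\times N_r$ by a central subgroup and apply \cite[Theorems 9.9 and 9.10]{Nav}.
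\end{proof}

In particular, a group with a normal $p$-subgroup that contains its own centralizer has only one $p$-block.

A block $B$ of $G$ is \emph{reduced} if, for every $N\normal G$,
\begin{itemize}
\item $B$ covers a unique block $B_N$ of $N$, and
\item if $B_N$ is nilpotent, then $N\leq\zent G\oh pG$.
\end{itemize}
In this case $\oh{p'}G\leq\zent G$.

\begin{thm}[Fong--Reynolds, K\"ulshammer--Puig]\label{thm:KP}
For every block $B$ there is a reduced block of some finite group with the same number of irreducible characters as $B$ and with isomorphic defect groups.
\end{thm}
\begin{proof}
This is the standard outcome of applying alternately the Fong--Reynolds correspondence and the main theorem of \cite{KP}. See the proof of \cite[Proposition 6.1]{EKKS}, and \cite{AE}.
\end{proof}

\subsection{The reduction theorem}

The following result on finite groups will be proved in Section \ref{sec:proof}.

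\begin{thm}\label{thm:sylow}
There is an absolute constant $c$ with the following properties.
\begin{enumerate}
\item If $\oh{p'}X=1$ and $P$ is a Sylow $p$-subgroup of $X$, then $|P:\oh pX|\leq k(P)^c$.
\item If $L$ is quasisimple and $P$ is the image in $L/\zent L$ of a defect group of a $p$-block of $L$, then $|P|\leq k(P)^c$.
\end{enumerate}
\end{thm}

We first use it to control the defect groups of reduced blocks.

\begin{thm}\label{thm:reduction}
Let $B$ be a reduced $p$-block of $G$ with defect group $D$. Then $|D:\oh pG|\leq k(D)^c$.
\end{thm}
\begin{proof}
Let $L_1,\dots,L_n$ be the components of $G$, and put $E=L_1\cdots L_n$, $K=\cent GE$ and $N=EK$. Then $N$ is the central product of $L_1,\dots,L_n$ and $K$. By Lemma \ref{lem:blocks}(iii) and (iv),
$$D\cap N=D_1\cdots D_nD_0,$$
where $D_0\leq K$ and, for $i\geq1$, $D_i$ is a defect group of the unique block $b_i$ of $L_i$ covered by $B_N$. Let $\overline{D_i}$ be the image of $D_i$ in $L_i/\zent{L_i}$.

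\textit{Step 1. We have $\overline{D_i}\neq1$ for $1\leq i\leq n$.}

Since $B_N$ is $G$-invariant, $G$ permutes the blocks $b_i$. Suppose that $\overline{D_i}=1$, and let $L$ be the product of the $G$-conjugates of $L_i$. By Lemma \ref{lem:blocks}(iv), the block $B_L$ has a central defect group, so it is nilpotent. Then $L\leq\zent G\oh pG$, which is absurd.

\textit{Step 2. The subgroup $D\cap N$ is large in $D$.}

The centralizer of $E/\zent E$ in $G/\zent E$ is $K/\zent E$. By Step 1, Lemma \ref{lem:components} applies to the image of $D$ in $G/\zent E$, and it gives the claim.

\textit{Step 3. The subgroup $D\cap K$ is large in $D\cap N$.}

The quotient $(D\cap N)/(D\cap K)$ is isomorphic to $\overline{D_1}\times\dots\times\overline{D_n}$. By Theorem \ref{thm:sylow}(ii), its order is at most
$$\prod_{i=1}^n k(\overline{D_i})^c=k(\overline{D_1}\times\dots\times\overline{D_n})^c\leq k(D\cap N)^c.$$

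\textit{Step 4. The subgroup $Q=\oh pG$ is large in $D\cap K$.}

Let $Z=\oh{p'}G\leq\zent G$. The group $K$ has no components and contains the Fitting subgroup $Q\times Z$ of $G$. Hence $\mathbf F^*(K)=Q\times Z$ and $\cent KQ\leq Q\times Z$. Applying Lemma \ref{lem:blocks}(iii) to the block $B_K$ and the normal subgroup $Q\times Z$, we see that $D\cap K$ is a Sylow $p$-subgroup of $K$. Since $\oh{p'}{K/Z}=1$ and $\oh p{K/Z}=QZ/Z$, the claim follows from Theorem \ref{thm:sylow}(i).

Steps 2, 3 and 4 together show that $Q$ is large in $D$.
\end{proof}

\begin{pro}\label{pro:count}
Let $B$ be a reduced $p$-block of $G$ with defect group $D$, and let $Q=\oh pG$. Then
$$k(B)\leq k(Q)^5\,|D:Q|^2.$$
\end{pro}
\begin{proof}
Put $C=\cent GQ$ and $M=QC$. As $M$ is a central product, every irreducible character in $B_M$ is determined by an irreducible character of $Q$ and an irreducible character in $B_C$. The block $B_C$ has defect group $\cent DQ$, and $D\cap M=Q\,\cent DQ$. So Lemma \ref{lem:blocks}(i) gives
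$$k(B_M)\leq k(Q)\,|\cent DQ|^2=k(Q)\,|\zent Q|^2\,|D\cap M:Q|^2.$$

By Lemma \ref{lem:blocks}(iii) we have $|G:M|_p=|D:D\cap M|$. The group $G/M$ acts on $V=Q/\Phi(Q)$, and the kernel of this action is a $p$-group. Let $X$ be any subgroup of $G/M$. In $V\rtimes X$, the normal $p$-subgroup $V\times\cent XV$ contains its centralizer, so $V\rtimes X$ has only one $p$-block. Therefore
$$k(X)\leq k(V\rtimes X)\leq |V|^2\,|D:D\cap M|^2.$$

Every irreducible character in $B$ lies over one in $B_M$. By Lemma \ref{lem:classes}(ii),
$$k(B)\leq k(Q)\,|\zent Q|^2\,|V|^2\,|D:Q|^2.$$
Finally, both $|\zent Q|$ and $|V|$ are at most $k(Q)$.
\end{proof}

We can now deduce Theorem \ref{thm:A}.

\begin{cor}
If $B$ is a $p$-block with defect group $D$, then $k(B)\leq k(D)^c$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:KP} we may assume that $B$ is a reduced block of $G$. Let $Q=\oh pG$. Since $k(Q)\leq|D:Q|\,k(D)$, Proposition \ref{pro:count} gives $k(B)\leq k(D)^5|D:Q|^7$. Now apply Theorem \ref{thm:reduction}.
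\end{proof}

\section{Some results on Sylow subgroups}\label{sec:sylow}

\subsection{Simple groups}

\begin{pro}\label{pro:simple}
If $P$ is a Sylow $p$-subgroup of a nonabelian simple group $S$, then $|P|\leq k(P)^c$.
\end{pro}
\begin{proof}
By Lemma \ref{lem:classes}(iii), the claim holds whenever $P$ has bounded derived length. This covers any finite list of simple groups. It also covers the groups of Lie type of bounded rank, since by Zassenhaus' theorem solvable linear groups of bounded degree have bounded derived length. So we may assume that $P\neq1$, and that $S$ is an alternating group of degree $n\geq20$ or a classical group whose natural module has dimension $n\geq20$.

\textit{The defining characteristic.} Suppose that $S$ is classical over $\mathbb F_q$, with $q$ a power of $p$. Consider the stabilizer of a maximal totally singular subspace, or $S$ itself in the linear case. It shows that $P$ maps onto the unitriangular group of some degree $m\geq n/2-1$ over $\mathbb F_{q_0}$, where $q_0\in\{q,q^2\}$. Hence $P$ maps onto the unitriangular group $U$ of degree $3a$, where $a=\lfloor m/3\rfloor\geq n/10$.

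Let $N\normal U$ consist of the matrices whose three diagonal $a\times a$ blocks are identity matrices. Then $|U:N|=q_0^{3a(a-1)/2}$, and $N$ has an abelian quotient of order $q_0^{2a^2}$. Thus
$$k(P)\geq k(U)\geq k(N)/|U:N|\geq q^{a^2/2}\geq q^{n^2/200}.$$
(This is a crude form of the estimate of G. Higman \cite{Hig}.) Since $|P|\leq q^{n^2}$, we are done.

\textit{The remaining cases.} Let $\widehat P$ be a Sylow $p$-subgroup of $\SSS_n$ if $S$ is alternating, and of the corresponding general linear, unitary, symplectic or orthogonal group otherwise. By \cite{Weir} and \cite{CF},
$$\widehat P=U\times A,\qquad U=T\wr W.$$
Here $W$ is a Sylow $p$-subgroup of some $\SSS_w$, the group $T\neq1$ is metabelian, and $A$ is abelian with $|A|\leq|T|$. (If $S$ is alternating or $p$ is odd, then $T$ is cyclic and $A=1$. Otherwise $T$ is a Sylow $2$-subgroup of a classical group of dimension $2$.) Moreover $P\cong P_1/P_2$, where $P_2\normal P_1\leq\widehat P$ and both $|\widehat P:P_1|$ and $|P_2|$ are at most $|T|$.

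Looking at the supports of the elements of the base group $T^w$, we see that $U$ has at most $k(U)$ orbits on the subsets of $\{1,\dots,w\}$. By Lemma \ref{lem:subsets}, the base group is large in $U$. As it is metabelian, $|U|\leq k(U)^{c_0}$ for an absolute constant $c_0$. By Lemma \ref{lem:classes}(i) we have $k(U)\leq k(\widehat P)\leq|T|^2k(P)$, so
$$|U|\leq|T|^{2c_0}k(P)^{c_0}.$$
If $w\geq4c_0$, then $|T|^{2c_0}\leq|U|^{1/2}$, and hence $|P|\leq|U|^2\leq k(P)^{4c_0}$. If $w<4c_0$, then $\widehat P$, and so $P$, has bounded derived length.
\end{proof}

We write $R(X)$ for the largest normal $p$-solvable subgroup of a finite group $X$.

\begin{cor}\label{cor:radical}
If $P$ is a Sylow $p$-subgroup of a finite group $X$, then $P\cap R(X)$ is large in $P$.
\end{cor}
\begin{proof}
We may assume that $R(X)=1$. Then the socle $S$ of $X$ is a direct product of nonabelian simple groups $S_i$ of order divisible by $p$, and $\cent XS=1$. By Lemma \ref{lem:components}, $P\cap S$ is large in $P$. It is the direct product of the Sylow subgroups $P\cap S_i$, so $|P\cap S|\leq k(P\cap S)^c$ by Proposition \ref{pro:simple}.
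\end{proof}

\subsection{The $p$-solvable groups}

Let $X$ be $p$-solvable with $\oh{p'}X=1$, and let $P$ be a Sylow $p$-subgroup of $X$. By the theorems of Gasch\"utz and Hall--Higman, $V=\oh pX/\Phi(X)$ is a faithful completely reducible module for $H=X/\oh pX$. The group $S=P/\oh pX$ is a Sylow $p$-subgroup of $H$, and it has at most $k(P)$ orbits on $V$. We keep this notation in the next result.

\begin{pro}\label{pro:psolvable}
We have $|P:\oh pX|\leq k(P)^c$. If $p$ is odd, then also
$$|V|\leq k(P)^{(p-1)^2/(p^2-3p+1)}.$$
\end{pro}
\begin{proof}
Suppose first that $p$ is odd, and let $n=\dim V$. We use T. R. Wolf's bound \cite{Wolf}
$$|S|\leq|V|^{p/(p-1)^2},$$
which can be seen as follows. By Isaacs' version of the Fong--Swan theorem \cite[Chapter 10]{Nav}, the Brauer character of $V$ lifts to a $p$-rational character of $H$. The lift is faithful because $\oh pH=1$. So $S$ has a faithful rational-valued character of degree $n$, and Schur's theorem gives
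$$\log_p|S|\leq\sum_{i\geq0}\left\lfloor\frac n{p^i(p-1)}\right\rfloor\leq\frac{np}{(p-1)^2}.$$
Since $|V|\leq k(P)\,|S|$, we obtain the stated bound for $|V|$. In particular $|S|\leq|V|\leq k(P)^4$.

Now let $p=2$, so that $H$ is solvable. We use a theorem of S. Seager \cite{Sea}, in the form stated in \cite[Section 2]{Kel}: a solvable irreducible linear group on a finite vector space $U$ either has at least $|U|^{1/37}$ orbits, or is contained in a wreath product $\Gamma(q)\wr\SSS_t$ in its natural action. Here $\Gamma(q)$ is the semilinear group of the field $\mathbb F_q$.

Write $V=V_0\oplus V_1$, where $V_0$ is a sum of irreducible modules of the first kind and $V_1$ is a sum of irreducible modules of the second kind. The number of orbits on a direct sum is at least the product of the numbers of orbits on the summands. Hence $|V_0|\leq k(P)^{37}$.

We have $V_1=W_1\oplus\dots\oplus W_n$, where $H$ permutes the $W_j$, and the stabilizer of $W_j$ acts on it as a subgroup of $\Gamma(2^{f_j})$ with $f_j=\dim W_j$. Considering supports, Lemma \ref{lem:subsets} gives $2^n\leq k(P)^c$. A Sylow $2$-subgroup of $\Gamma(2^f)$ has order at most $f\leq2^{1+f/2}$. So $S$ induces on $V_1$ a group of order at most
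$$2^n\prod_jf_j\leq4^n|V_1|^{1/2}.$$
Therefore $|V_1|^{1/2}\leq4^nk(P)$, and $|V|$ is at most a fixed power of $k(P)$. Finally, $|S|\leq|H|\leq|V|^3$ by the P\'alfy--Wolf theorem \cite[Theorem 3.5]{MW}.
\end{proof}

For $p$-solvable groups the $k(GV)$-theorem now gives an explicit form of Theorem \ref{thm:A}.

\begin{pro}\label{pro:explicit}
Let $p$ be odd and let $B$ be a $p$-block of a $p$-solvable group $G$ with defect group $D$. Then
$$k(B)\leq k(D)^{2+p/(p^2-3p+1)}.$$
\end{pro}
\begin{proof}
By Fong's reduction \cite[Chapter 10]{Nav}, we may assume that $Z=\oh{p'}G$ is central, that $D$ is a Sylow $p$-subgroup and that $\Irr(B)=\Irr(G|\lambda)$ for some $\lambda\in\Irr(Z)$. Then $k(B)\leq k(X)$, where $X=G/Z$.

Now $k(X)$ is the sum, over the classes of $p$-elements $u$ of $X$, of the number of $p$-regular classes of $\cent Xu$. There are at most $k(D)$ terms. The term for $u$ is at most $k(K)$, where $K$ is a Hall $p'$-subgroup of $\cent Xu$. Since $K$ acts faithfully and coprimely on the module $V$ above, we have $k(K)\leq k(V\rtimes K)\leq|V|$ by \cite{GMRS}. Thus $k(B)\leq k(D)|V|$, and Proposition \ref{pro:psolvable} applies.
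\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to prove Theorem \ref{thm:sylow}.

\subsection{Centralizers in simple groups}

Let $\delta(X)$ be the derived length of a Sylow $p$-subgroup of $R(X)$. If $N\normal X$, then
$$\delta(N)\leq\delta(X)\leq\delta(N)+\delta(X/N),$$
and $\delta(X/N)\leq\delta(X)$ if $N$ is central. For a direct product, $\delta$ is the maximum of its values on the factors. Also $\delta(X)=0$ if $X$ is a $p'$-group or a nonabelian simple group.

By Corollary \ref{cor:radical} and Lemma \ref{lem:classes}(iii), we have:
\begin{equation}\label{eq:delta}
\text{if $\delta(X)$ is bounded and $P\in\mathrm{Syl}_p(X)$, then }|P|\leq k(P)^c.
\end{equation}

We also need the following remark. Let $Z\leq\zent L$ and let $x\in L$ be $p$-regular. If a $p$-element $y$ satisfies $[x,y]\in Z$, then the order of $[x,y]$ divides both $o(x)$ and $o(y)$, so $[x,y]=1$. Hence a Sylow $p$-subgroup of $\cent Lx$ maps onto a Sylow $p$-subgroup of $\cent{L/Z}{xZ}$.

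\begin{pro}\label{pro:centralizer}
Let $s$ be a $p$-regular element of a nonabelian simple group $S$, and let $P$ be a Sylow $p$-subgroup of $\cent Ss$. Then $|P|\leq k(P)^c$.
\end{pro}
\begin{proof}
As in Proposition \ref{pro:simple}, we may assume that $S$ is alternating or classical, of degree at least $20$.

If $S=\AAA_n$, then $\cent Ss$ is a normal subgroup of a direct product of groups $\CCC_i\wr\SSS_{m_i}$. Since $\delta(\SSS_m)\leq2$ for all $m$, we have $\delta(\cent Ss)\leq3$, and \eqref{eq:delta} applies.

Otherwise write $S=\mathcal G^F/Z$, where $\mathcal G$ is a simple, simply connected algebraic group of classical type, $F$ is a Frobenius map and $Z=\zent{\mathcal G^F}$. For the standard facts on these groups we refer to \cite{MT}. Let $x$ be a $p$-regular preimage of $s$, and let $\mathcal C=\cent{\mathcal G}x$. By the remark above, $P$ is isomorphic to a Sylow $p$-subgroup of $\mathcal C^F/Z$. So it suffices to bound $\delta(\mathcal C^F)$.

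Let $x=tu$ be the Jordan decomposition, with $t$ semisimple. By Steinberg's theorem, $\mathcal H=\cent{\mathcal G}t$ is connected reductive. Its simple factors are of classical type, and $\mathcal C=\cent{\mathcal H}u$. Since $u$ is unipotent, $\mathcal C/\zent{\mathcal H}$ is the centralizer of the image of $u$ in the adjoint group of $\mathcal H$. In an adjoint group of classical type, the centralizer of a unipotent element has an elementary abelian $2$-group as its group of components (see \cite{LS}). Hence $\mathcal C/\mathcal C^\circ$ is metabelian, and
$$\delta(\mathcal C^F)\leq\delta((\mathcal C^\circ)^F)+2.$$

Let $\mathcal U$ be the unipotent radical of $\mathcal C^\circ$ and let $\mathcal M=\mathcal C^\circ/\mathcal U$. If $p$ is the defining characteristic, then $u=1$ and $\mathcal U=1$. So in every case $\mathcal U^F$ is a $p'$-group, and $\delta((\mathcal C^\circ)^F)\leq\delta(\mathcal M^F)$.

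Finally, $\mathcal M$ is connected reductive. Modulo a central subgroup, $\mathcal M^F$ is a normal subgroup of $(\mathcal M_{\rm ad})^F$. The latter is a direct product of groups, each of which either has bounded order or is an extension of a nonabelian simple group by an abelian group. Hence $\delta(\mathcal M^F)$ is bounded, as required.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:sylow}]
For (i), let $R=R(X)$. By Corollary \ref{cor:radical}, $P\cap R$ is large in $P$. Since $\oh{p'}R=1$ and $\oh pR=\oh pX$, Proposition \ref{pro:psolvable} shows that $\oh pX$ is large in $P\cap R$.

For (ii), Lemma \ref{lem:blocks}(ii) and the remark before Proposition \ref{pro:centralizer} show that $P$ is a Sylow $p$-subgroup of the centralizer of a $p$-regular element of $L/\zent L$. Now apply Proposition \ref{pro:centralizer}.
\end{proof}

This completes the proof of Theorem \ref{thm:A}. Notice that there is no polynomial bound in the other direction. For a fixed $p$, the principal block of $\SSS_n$ has at most $\exp(O(\sqrt n))$ characters, while the proof of Proposition \ref{pro:simple} shows that the number of classes of its defect group grows exponentially with $n$.

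\section{The counterexamples}\label{sec:ex}

Every group $G$ in this section is solvable with $\oh{p'}G=1$. Thus its principal block $B$ is its only $p$-block, $k(B)=k(G)$, and $D$ is a Sylow $p$-subgroup of $G$. Both constructions start from a group with more classes than its Sylow subgroup. A wreath product with a $p$-group amplifies this excess, while $k_0(B)$ and $l(B)$ grow more slowly.

\subsection{The first inequality}

Let $P$ be extraspecial of order $p^3$, of exponent $p$ if $p$ is odd and quaternion if $p=2$. Then $P$ has an automorphism of order $p+1$ that centralizes $\zent P$ and acts on $P/\zent P$ as a generator of a nonsplit torus of $\SL_2(p)$. Let $A=P\rtimes\CCC_{p+1}$. For $p=2$ this is $\SL_2(3)$.

The group $\CCC_{p+1}$ permutes the nontrivial linear characters of $P$ semiregularly, and fixes the $p-1$ characters of degree $p$. So $A$ has $p+1$ linear characters, $p-1$ irreducible characters of degree $p+1$, and $p^2-1$ of degree $p$. Hence
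$$\alpha=k(A)=p^2+2p-1\quad\text{is larger than}\quad\beta=k(P)=p^2+p-1,$$
and $A$ has exactly $2p$ irreducible characters of $p'$-degree.

\begin{proof}[Proof of Theorem \ref{thm:B}(i)]
Let $n>1$ be a power of $p$ and let $G=A\wr\CCC_n$, so that $D=P\wr\CCC_n$. By Lemma \ref{lem:classes}(i),
$$k(B)\geq\alpha^n/n.$$
An irreducible character of $G$ of $p'$-degree restricts irreducibly to $A^n$. It is therefore one of the $n$ extensions of a character $\theta\times\dots\times\theta$, where $\theta\in\Irr(A)$ has $p'$-degree. Thus $k_0(B)=2pn$.

Since $D/D'\cong P/P'\times\CCC_n$, the subgroup $D'$ has index $p^2$ in $P^n$. So $k(D')\leq p^2\beta^n$, and
$$k_0(B)\,k(D')\leq2p^3n\,\beta^n.$$
Any $\varepsilon>0$ with $\beta^{1+\varepsilon}<\alpha$ now works for all sufficiently large $n$.
\end{proof}

For $p=2$ and $n=32$ these estimates give
$$\frac{k(B)}{k_0(B)\,k(D')}\geq\frac{(7/5)^{32}}{16384}>2.$$

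\subsection{The second inequality}

Let $p=2$. Here we need a group with only two $2$-regular classes, in which the ratio between the class numbers of the group and of its Sylow subgroup is still close to $7/5$. Let
$$G_0=\CCC_{512}\rtimes\GL_2(3),$$
where $\SL_2(3)$ centralizes $\CCC_{512}$ and the other elements of $\GL_2(3)$ invert it. Then $\oh2{G_0}=\CCC_{512}\times\QQQ_8$ contains its centralizer, and the quotient by it is $\SSS_3$. So $G_0$ has two $2$-regular classes. Since $\CCC_{512}\times\SL_2(3)$ has index $2$,
$$k(G_0)\geq512\cdot7/2=1792.$$
A Sylow $2$-subgroup $D_0$ of $G_0$ contains $\CCC_{512}\times\QQQ_8$ with index $2$. It fixes exactly $2\cdot3=6$ of the $2560$ irreducible characters of this subgroup, so
$$k(D_0)=(2560-6)/2+2\cdot6=1289.$$

\begin{proof}[Proof of Theorem \ref{thm:B}(ii)]
Define $G_{j+1}=G_j\wr\CCC_2$ and $D_{j+1}=D_j\wr\CCC_2$. Then $D_j$ is a Sylow $2$-subgroup of $G_j$. Let $B_j$ be the unique $2$-block of $G_j$, and write $a_j=k(B_j)$, $d_j=k(D_j)$ and $l_j=l(B_j)$. Counting characters, and $2$-regular classes, of a wreath product with $\CCC_2$, we get
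$$a_{j+1}=\frac{a_j(a_j+3)}2,\qquad d_{j+1}=\frac{d_j(d_j+3)}2,\qquad l_{j+1}=\frac{l_j(l_j+1)}2.$$
Consequently
$$\frac{a_{j+1}}2\geq\Big(\frac{a_j}2\Big)^2,\qquad\frac{d_{j+1}+3}2\leq\Big(\frac{d_j+3}2\Big)^2,\qquad\frac{l_{j+1}+1}2\leq\Big(\frac{l_j+1}2\Big)^2.$$
The values $l_0,\dots,l_5$ are $2$, $3$, $6$, $21$, $231$ and $26796$. Put $n=2^j$. Since $(l_3+1)/2=11<1.35^8$, we have for $j\geq3$
$$a_j\geq2\cdot896^n,\qquad d_j\leq2\cdot646^n,\qquad l_j\leq2\cdot1.35^n.$$
Therefore $l(B_j)\,k(D_j)\leq4\cdot873^n$. Any $\varepsilon>0$ with $873^{1+\varepsilon}<896$ works for all sufficiently large $j$.
\end{proof}

The second inequality in \eqref{eq:MN} already fails for $G_5$, because
$$\frac{k(B_5)}{k(D_5)}\geq\Big(\frac{896}{646}\Big)^{32}>1.38^{32}>29000>26796=l(B_5).$$

\end{document}
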